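# Quasiconformal Homeomorphisms Between Different Contact Structures on a 3-Manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth quasiconformal mapping between CR 3-manifolds preserves the contact structure. This paper shows that without smoothness nothing of the contact topology survives except the orientation. Every orientation preserving homeomorphism between closed, strongly pseudoconvex CR 3-manifolds is a uniform limit of quasiconformal homeomorphisms. These can be taken bi-Lipschitz for the Carnot–Carathéodory distances and smooth off a closed null set. Hence Lempert's distance between two such manifolds is finite exactly when they are homeomorphic as oriented manifolds. In particular, every overtwisted 3-sphere is bi-Lipschitz equivalent to the standard one, and there are quasiconformal homeomorphisms which cannot be approximated by contact diffeomorphisms.

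*Key words:* contact and CR structures, quasiconformality, bi-Lipschitz equivalence, Lutz twist.

*Subject classification:* 30L10, 32V05, 53C17, 57K33.

## 1. Introduction

The Teichmüller distance between two closed Riemann surfaces of the same genus is finite for a simple reason: every orientation preserving diffeomorphism between them is quasiconformal. So the quasiconformal classification of closed surfaces is the topological one, and the theory can pass at once to extremal problems.

Lempert proposed to compare strongly pseudoconvex CR 3-manifolds in the same way, by the infimum of $\log K(f)$ over all quasiconformal homeomorphisms $f$. Tang [18, 19] studied the resulting extremal problem and its relation to embeddability. Here a smooth quasiconformal mapping must be a contact transformation, so the problem was posed for CR structures on one contact manifold. But a closed oriented 3-manifold carries infinitely many non-isotopic contact structures, and the overtwisted ones support no embeddable CR structure.

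The analytic theory of these mappings, developed by Korányi and Reimann [9] and by Margulis and Mostow [11] among others, points toward rigidity. They are differentiable almost everywhere in the sense of Pansu. The 1-quasiconformal ones are smooth, by Capogna, Citti, Le Donne and Ottazzi [2]. They respect the Rumin complex, by Kleiner, Müller and Xie [8], and Pansu and Tripaldi [16] used this to distinguish certain noncompact contact sub-Riemannian manifolds.

Two questions therefore precede the extremal problem. The first is whether quasiconformally equivalent CR 3-manifolds have isomorphic contact structures. This is the three-dimensional case of a question of Pansu [15, Question 1]. The second is whether a quasiconformal homeomorphism can be approximated by smooth ones.

In this paper we answer both in the negative. We prove that *every orientation preserving homeomorphism between closed, strongly pseudoconvex CR 3-manifolds is a uniform limit of bi-Lipschitz quasiconformal homeomorphisms* (Theorem 6.1). This gives the quasiconformal classification of these manifolds (Corollary 6.3), and shows that smooth approximation fails on each of them (Corollary 6.4). The main step is to realize a Lutz twist by a bi-Lipschitz homeomorphism (Theorem 5.2).

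The idea is as follows. A Lutz twist amounts to cutting out a certain tube and gluing it back after a quarter turn. The turn is a contact transformation near the boundary, but it does not extend as one over the core. We fold the tube by a contact isotopy into a much thinner and longer tube (Section 3). We show that this can be repeated with no accumulation of conformal distortion (Section 4). The quarter turn then extends over the successive shells, and by the identity over the intersection of the tubes (Section 5).

Nested tubes of bounded geometry were used in Euclidean quasiconformal theory by Freedman and Skora [5] and by Semmes [17]. The choice of the tube is guided by Lutz's work on invariant contact structures [10] and Giroux's on convex surfaces [7]. The last step rests on Eliashberg's classification of overtwisted structures [4, 1].

## 2. Quasiconformal Homeomorphisms and a Model Tube

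Contact structures $\xi=\operatorname{Ker}\eta$ are smooth and cooriented, and the manifold is oriented by $\eta\wedge d\eta$. Contact mappings are allowed to reverse the coorientation. A strongly pseudoconvex CR structure determines a conformal class of metrics on $\xi$. A metric in this class gives the Carnot–Carathéodory distance, the infimum of the lengths of Legendrian curves joining two points.

**Definition 2.1.** A homeomorphism between contact 3-manifolds is *admissible* if it is locally bi-Lipschitz for the Carnot–Carathéodory distances, and is a smooth contact diffeomorphism off a closed set of measure zero.

*Remark.* The definition does not depend on the metrics. Volume is locally comparable to 4-dimensional Hausdorff measure, so inverses and compositions of admissible mappings are admissible. On a closed manifold an admissible mapping is $L$-bi-Lipschitz for some $L$. It is then absolutely continuous on every Legendrian curve, and almost everywhere it has an ordinary differential which preserves the contact bundle and has dilatation at most $L^2$. So it is quasiconformal both in the metric sense and in the sense of [18, Definition 2.1].

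Our model is the space of directions in a plane. Write $(y,u)$ for a point of the plane and $(\cos\phi,\sin\phi)$ for a direction. Put
$$
\widetilde W=\mathbb R^2\times(-\pi,2\pi),\qquad W=\mathbb R^2\times(-\tfrac\pi2,\tfrac{3\pi}2),\qquad \eta=\sin\phi\,dy-\cos\phi\,du. \tag{2.1}
$$
The contact bundle is spanned by $X_1=\partial_\phi$ and $X_2=\cos\phi\,\partial_y+\sin\phi\,\partial_u$. The characteristic vector field is $T=\sin\phi\,\partial_y-\cos\phi\,\partial_u$. The contact vector field with Hamiltonian $H$ is
$$
HT-(X_2H)X_1+(X_1H)X_2. \tag{2.2}
$$
An isotopy of contact embeddings of a compact domain extends to an ambient contact isotopy: one extends its Hamiltonian and cuts it off. The same holds for periodic isotopies of domains which are compact modulo the period.

Diffeomorphisms of the plane act on directions by contact transformations. We use the lifts, fixing the level $\phi=0$, of
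$$
\begin{aligned}
U_t(y,u)&=(y+t,u), & c_s(y,u)&=(y,e^{-s}u),\\
P_Y(y,u)&=(Y(y),u),\qquad & S_t(y,u)&=(y+tu,u).
\end{aligned}\tag{2.3}
$$
Here $Y$ is an increasing diffeomorphism of $\mathbb R$, and we write $P_b$ when $Y(y)=by$. All of these preserve $\widetilde W$. The first three preserve $W$, commute with $c_s$, and preserve the *wall*
$$
\Sigma=\{u=0,\ 0\le\phi\le\pi\}.
$$

On each region where $\sin\phi\neq0$ we also use the coordinates $(\tau,n,u)$, where
$$
n=\cot\phi,\qquad \tau=y-un,\qquad \eta=\sin\phi\,(d\tau+u\,dn). \tag{2.4}
$$
In them $U_t$ translates $\tau$ and $S_t$ translates $n$. If $N'>0$, the mapping $(\tau,n,u)\mapsto(\tau,N(n),u/N'(n))$ is contact. Apply this on $-\pi<\phi<0$ with a diffeomorphism $N:\mathbb R\to(-\infty,0)$ such that $N(n)=n$ for $n\le-1$, and symmetrically on $\pi<\phi<2\pi$. We obtain a contact diffeomorphism
$$
\Theta:\widetilde W\to W
$$
which commutes with all $U_t$ and is the identity for $-\pi/4\le\phi\le5\pi/4$.

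**Lemma 2.2.** *There are coordinates $(\vartheta,r,z)\in(\mathbb R/2\pi\mathbb Z)\times\mathbb R^2$ on $W\setminus\Sigma$ in which $c_s$ adds $s$ to $r$, $U_t$ adds $t$ to $z$, and $\eta$ is a positive multiple of*
$$
\eta'=\cos2\vartheta\,dz+\sin2\vartheta\,dr. \tag{2.5}
$$
*The difference $z-y$ depends only on $\vartheta$.*

*Proof.* The generator of $c_s$ is $-u\partial_u-\sin\phi\cos\phi\,\partial_\phi$. In the $(u,\phi)$-strip let $\Gamma$ be the boundary of the rectangle $|u|\le1$, $-\pi/4\le\phi\le5\pi/4$, with rounded corners. Every orbit outside $\Sigma$ crosses $\Gamma$ once, transversally. Hence $W\setminus\Sigma=\Gamma\times\mathbb R^2$, with coordinates $y$ and the flow time $r'$ on the second factor.

On $\Gamma$ we have $(\eta(\partial_y),\eta(\partial_{r'}))=(\sin\phi,u\cos\phi)\ne0$. The contact structure is invariant under both flows, so the contact condition says that the argument of this vector has nonzero derivative along $\Gamma$. Since $\sin\phi$ has four zeros on $\Gamma$, the vector turns twice. Call its argument $2\vartheta$. A positive multiple of $\eta$ is then
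$$
\cos2\vartheta\,dy+\sin2\vartheta\,dr'+k(\vartheta)\,d\vartheta .
$$
Put $z=y+\frac k2\sin2\vartheta$ and $r=r'-\frac k2\cos2\vartheta$. ∎

Define the *tubes* $V_a=\Sigma\cup\{r\ge a\}$, and put $V=V_0$. Each tube is the product of the $y$-axis with a closed disc, its *cross-section*. We have $V_a=c_a(V)$, and the tubes shrink to $\Sigma$ as $a\to\infty$. The *quarter turn*
$$
\rho(\vartheta,r,z)=(\vartheta+\tfrac\pi2,r,z) \tag{2.6}
$$
is a contact diffeomorphism of $W\setminus\Sigma$, with $\rho^*\eta'=-\eta'$. It commutes with $U_t$ and $c_s$, and changes $y$ by a bounded amount. It permutes cyclically the four components of $\{\sin\phi=0\}\setminus\Sigma$.

Unless stated otherwise, derivatives and distances in $W$ are Euclidean, in the coordinates $(y,u,\phi)$. A family of embeddings is called *bounded* if, in each positive order, the derivatives of its members and of their inverses have a common bound.

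**Lemma 2.3.** *Let $Y$ range over a bounded family of increasing diffeomorphisms of $\mathbb R$. There are a constant $a$ and contact diffeomorphisms $R_Y$ of $W\setminus\Sigma$ such that*
$$
R_Y=\rho\ \text{ outside }V_1,\qquad R_Y=P_Y\rho P_Y^{-1}\ \text{ on }V_a\setminus\Sigma .
$$
*On each shell $V\setminus V_{a'}$ they form a bounded family and move points by a bounded amount. If $Y(y+\ell')=Y(y)+\ell$, then $R_Y$ commutes with $U_\ell$.*

*Proof.* Put $Z_t(y)=(1-t)y+tY^{-1}(y)$ and $\rho_t=P_{Z_t}^{-1}\rho P_{Z_t}$. This contact isotopy joins $\rho$ to $P_Y\rho P_Y^{-1}$ and commutes with $c_s$. In the periodic case it commutes with $U_\ell$, since $Z_t(y+\ell)-Z_t(y)$ does not depend on $y$.

To estimate $\rho_t$ near $y=y_0$ we may replace $Z_t$ by $Z_t-Z_t(y_0)$, because $\rho$ commutes with translations. These functions and all their derivatives in $(t,y)$ are uniformly bounded when $|y-y_0|$ is bounded. Hence the Hamiltonian of $\rho_t\rho^{-1}$ with respect to $\eta'$ is uniformly bounded on $\{r=0\}$, with all its derivatives. It does not depend on $r$.

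Multiply it by a function of $r$ which is $0$ for $r\le1$ and $1$ for $r\ge2$. Let $\kappa$ be the resulting time one map, and put $R_Y=\kappa\rho$. The velocity in the coordinates $(\vartheta,r,z)$ is bounded. So trajectories starting in $r\ge a$ stay in $r\geq 2$ if $a$ is large, and all assertions follow. ∎

We represent a CR structure on a subset of $W$ by the matrix $g$ of its conformal metric in the frame $X_1,X_2$, normalized by $\det g=1$. If $h^*\eta=\lambda_h\eta$, the matrix of $h_*$ in this frame has determinant $\lambda_h$. Let $A_h$ be that matrix divided by $|\lambda_h|^{1/2}$. Then
$$
h^*g=A_h^t\,(g\circ h)\,A_h. \tag{2.7}
$$
We use operator norms. Note that $|A_h^{-1}|=|A_h|$.

## 3. Folding the Tube

The plane $\Pi=\{\phi=\pi/2\}$, on which $n=0$ and $\tau=y$, cuts $V$ lengthwise. We first move the tube so that it meets $\Pi$ only in cross-sectional discs, and is straight near them.

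**Lemma 3.1.** *There is a contact embedding $e:V\to W$ with the following properties.*

1. *It commutes with $U_{2\pi}$, and is isotopic to some $c_s|_V$ through contact embeddings which do so.*
2. *$e^{-1}(\Pi)$ is a union of discs $D_j$, $j\in\mathbb Z$. Each is a graph $y=y_j(u,\phi)$ over the cross-section of $V$, with $y_j<y_{j+1}$ and $y_{j+2}=y_j+2\pi$.*
3. *$e\circ U_t=S_{(-1)^jt}\circ e$ on $D_j$ for small $|t|$.*

*Proof.* Consider the plane curves
$$
\gamma(\sigma)=(\sigma-\kappa\sin2\sigma,\ \epsilon\sin\sigma).
$$
Let $\epsilon$ go from $0$ to $1$ with $\kappa=0$, and then let $\kappa$ go from $0$ to $1$. The vector $\gamma'$ is never a nonpositive multiple of $(1,0)$, so its argument $\theta$ stays in $(-\pi,\pi)$.

All these curves are embedded. This is clear for $\kappa=0$. For $\epsilon=1$, two parameters of equal height either differ by a multiple of $2\pi$, or are congruent to $\sigma$ and $\pi-\sigma$ with $|\sigma|<\pi/2$. In the latter case the abscissas differ, modulo $2\pi$, by $\pi-2\sigma+2\kappa\sin2\sigma\in(0,2\pi)$.

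In complex notation, $(y,u)\mapsto\gamma(y)+iu\gamma'(y)$ embeds a thin strip. Its lift sends $(y,0,\phi)$ to $(\gamma(y),\theta(y)+\phi)$, so it embeds a thin tube in $\widetilde W$. Composing with $\Theta$, we get a periodic contact isotopy of this tube in $W$, starting from the inclusion. Let $e'$ be its final embedding, for which $\epsilon=\kappa=1$.

The set $e'(\Sigma)$ meets $\Pi$ over the parameters with $|\theta|\le\pi/2$, that is, with $1-2\cos2\sigma\ge0$. These form the intervals $I_j=[\pi/6,5\pi/6]+j\pi$. Let $\gamma_j\subset\Pi$ be the arc over $I_j$. Let $v=e'_*\partial_y$, a contact vector field. Direct computation gives
$$
|\gamma'|^2\theta'=-\sin\sigma\,(3+4\cos^2\sigma),
$$
and along $\gamma_j$
$$
(-1)^jdn(v)=-(-1)^j\theta'>0,\qquad \eta(v)=1-2\cos2\sigma\ge0. \tag{3.1}
$$
On $I_j$ the angle $\theta$ runs monotonically through $[-\pi/2,\pi/2]$. So the implicit function theorem gives (2) for $e'$ on a thin tube.

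To obtain (3), put $v_t=(1-t)\partial_n+t(-1)^jv$ near $\gamma_j$, for $0\le t\le1$. Here $\partial_n$ is the generator of $S_t$. By (3.1), $v_t$ is a contact vector field transversal to $\Pi$. Let $u_t=\eta(v_t)|_\Pi$. Use as coordinates a point $(\tau,u)\in\Pi$ and the flow time $s$ of $v_t$. In them the contact structure is the kernel of $d\tau+u_t\,ds$, so $\partial_uu_t\ne0$. Hence the mapping $\iota_t$ which sends this point to the point with coordinates $(\tau,s,u_t)$ in (2.4) is a local contact diffeomorphism. It takes $v_t$ to $\partial_n$, and $\iota_0$ is the identity.

The arc $\iota_t(\gamma_j)\subset\Pi$ is given by
$$
\tau=\sigma-\sin2\sigma,\qquad u=(-1)^j\big[(1-t)|\sin\sigma|+t(1-2\cos2\sigma)\big],\qquad\sigma\in I_j .
$$
It is embedded because $\tau$ is strictly increasing on $I_j$. Its $\tau$-range has length $2\pi/3+\sqrt3$, which lies strictly between $\pi$ and $2\pi$. So different arcs with $j$ of the same parity are disjoint. Arcs of opposite parity lie on opposite sides of $u=0$. They reach this line only at their end points, and these have different values of $\tau$. Thus for every $t$ all the arcs are disjoint.

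So $\iota_t$ is a periodic contact isotopy of a neighborhood of $\bigcup\gamma_j$. On $\Pi$ its velocity is a multiple of $X_2=\partial_u$, so its Hamiltonian vanishes there. Cut the Hamiltonian off. By (2.2) the resulting ambient isotopy preserves $\Pi$. Compose $e'$ with its time one map, and precompose with $c_s$ for a large $s$. This gives $e$. ∎

Next we lengthen the straight parts and press the tube against the wall. The resulting embedding is a strong contraction, yet its conformal distortion stays bounded.

**Proposition 3.2.** *There is a constant $C_0$ such that for every sufficiently large $\Lambda$ there are a number $\ell_\Lambda\ge2\pi$ and a contact embedding $E:V\to W$ with the following properties.*

1. *$E\circ U_{\ell_\Lambda}=U_{2\pi/\Lambda}\circ E$. Through contact embeddings $V\to W$ satisfying this identity, $E$ is isotopic to some $c_sP_\beta|_V$, where $\beta=2\pi/(\Lambda\ell_\Lambda)$.*
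2. *$|dE|\le C_0\Lambda^{-1/2}$, and $E(V)$ lies within distance $C_0\Lambda^{-1/2}$ of $\Sigma$.*
3. *$|A_E|\le C_0$ and $|dA_E|\le C_0$.*

*Proof.* Let $B_j$ be the part of $V$ between $D_j$ and $D_{j+1}$. By Lemma 3.1, $e(B_j)$ lies in $\phi\le\pi/2$ for even $j$ and in $\phi\ge\pi/2$ for odd $j$. For $L\ge0$ define $e_L:V\to\widetilde W$ by
$$
\begin{aligned}
e_L(U_{(2j+1)L}\,x)&=S_{(-1)^jL}\,e(x), && x\in B_j,\\
e_L(U_{2jL+t}\,x)&=S_{(-1)^jt}\,e(x), && x\in D_j,\ |t|\le L .
\end{aligned}\tag{3.2}
$$
By Lemma 3.1(3) the formulas fit together smoothly, also in the parameter $L$. The even and odd blocks have been moved apart, and are joined across $|n|\le L$ by disjoint cylinders over the discs $e(D_j)$. So $e_L$ is a contact embedding. We have $e_0=e$ and $e_L\circ U_{2\pi+4L}=U_{2\pi}\circ e_L$.

Fix a smooth even function $\chi$ with values in $[0,1]$, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $(-1,1)$. Write $\nu=(1+N^2)^{1/2}$ and put
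$$
Q(N)=\big(1-\chi(N/\Lambda)\big)\Lambda^{-1/2}\nu^{3/2}+\chi(N/\Lambda)\,\Lambda .
$$
For $|N|\le\Lambda$, with constants independent of $\Lambda$,
$$
C^{-1}\le\frac{\Lambda Q^2}{\nu^3}\le C,\qquad \frac Q\nu\le C,\qquad |Q'|\le C\frac Q\nu,\qquad |Q''|\le C\frac Q{\nu^2}. \tag{3.3}
$$
Let $N(n)$ solve $N'=Q(N)$, $N(0)=0$, and define $L$ by $N(L+1)=\Lambda$. Then $L>0$ for large $\Lambda$, and $N(n)=\Lambda(n\mp L)$ for $\pm n\ge L+1$. On $0<\phi<\pi$ define the contact diffeomorphism
$$
\Delta(\tau,n,u)=\Big(\frac\tau\Lambda,\ N(n),\ \frac u{\Lambda N'(n)}\Big). \tag{3.4}
$$
For $\pm n\ge L+1$ it equals $\delta\circ S_{\mp L}$, where $\delta$ is the lift of $(y,u)\mapsto(y/\Lambda,u/\Lambda^2)$. These two formulas extend $\Delta$ to all of $\widetilde W$. Put
$$
E=\Delta\circ e_L,\qquad \ell_\Lambda=2\pi+4L .
$$

We check (2) and (3) first where $e_L$ takes values in $\{0<\phi<\pi,\ |n|\le L+1\}$. In the coordinates (2.4) use the frame
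$$
Z_1=u\partial_\tau-\partial_n=\sin^2\!\phi\;X_1,\qquad Z_2=\partial_u=X_2/\sin\phi,\qquad \partial_\tau .
$$
It is invariant under $S_t$ and $U_t$. By (3.2), $e_L$ is locally of the form $S_t\circ e\circ U_{t'}$, where $e$ takes values in $\pi/4\le\phi\le3\pi/4$. Therefore $u\circ e_L$, the matrix of $de_L$ in this frame, its inverse, and its first derivatives are bounded independently of $L$.

Differentiating (3.4) gives
$$
\Delta_*Z_1=w\,(\mu X_1+uQ'(N)X_2),\qquad \Delta_*Z_2=wX_2,\qquad \Delta_*\partial_\tau=\Lambda^{-1}\partial_y, \tag{3.5}
$$
where $w=\nu/(\Lambda Q)$ and $\mu=\Lambda Q^2/\nu^3$. By (3.3), $w\le C\Lambda^{-1/2}$, and $\mu$, $\mu^{-1}$, $Q'$ are bounded. Since $d/dn=Q\,d/dN$, the $n$-derivatives of $\mu$ and $Q'$ are bounded too. The $u$-coordinate of the image is $u/(\Lambda Q)=O(\Lambda^{-1/2})$. The scalar $w$ cancels in $A_E$, so (2) and (3) hold on this part of $V$.

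On the rest of $V$, locally $E=\delta\circ e\circ U_t$. Here $e$ takes values in a fixed subset of $W$ which is compact modulo translations and disjoint from $\Pi$. On that subset $u$ and $m=\tan\phi$ are bounded. Now
$$
\delta(y,u,m)=(y/\Lambda,\ u/\Lambda^2,\ m/\Lambda).
$$
This mapping multiplies both vectors of the contact frame $\partial_m$, $\partial_y+m\partial_u$ by $1/\Lambda$. That frame differs from $X_1,X_2$ by a smooth invertible matrix function of $m$. So (2) and (3) hold here as well. In particular $E(V)\subset W$.

The periodicity in (1) is clear. Replace $N(n)$ in (3.4) by $(1-t)n+tN(n)$. This function is affine for large $|n|$. There the mapping is the lift of a linear map preserving the horizontal direction, so it again extends to $\widetilde W$. This deforms $\Delta$ to $c_{\log\Lambda}P_{1/\Lambda}$.

Deform $e_L$ to $e_Lc_s$, with $s$ so large that $c_sP_b(V)\subset V$ for $2\pi/\ell_\Lambda\le b\le1$. Then follow the embeddings
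$$
e_{L'}\,c_s\,P_{(2\pi+4L')/\ell_\Lambda},\qquad L\ge L'\ge0,
$$
and finally use Lemma 3.1(1). Together these give an isotopy in $\widetilde W$ with the required periodicity. It ends at some $c_{s'}P_\beta$, and we may increase $s'$. Compose the isotopy with $\Theta$. For large $\Lambda$ and $s'$ this does not change its ends. ∎

## 4. Control of the Conformal Distortion

Iterating $E$ alone could multiply the distortion by a constant at each step. But $E$ only sees the CR structure very near the wall, and there the distortion can be reduced to an absolute constant beforehand.

Let $\mathcal G(B)$ be the set of smooth CR structures $g$ on $V$ which have a period $\ell\ge1$ in $y$ and satisfy $|g|+|dg|\le B$. A *move* is a contact diffeomorphism of $W$ which is the identity outside $V_1$. The moves in a bounded family have uniformly bounded displacement, because the cross-section of $V_1$ is bounded.

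**Proposition 4.1.** *Let $g\in\mathcal G(B)$ have period $\ell$. There are a move $\Psi$ commuting with $U_\ell$, an increasing diffeomorphism $Y$ with $Y(y+\ell')=Y(y)+\ell$ for some $\ell'$, and a number $a$, such that $h=\Psi P_Y$ satisfies*
$$
h(V_a)\subset V_1,\qquad |h^*g|\le8\ \text{ on }V_a. \tag{4.1}
$$
*The number $a$ depends only on $B$, and $\Psi$, $Y$ belong to bounded families depending only on $B$.*

*Proof.* Convolve $g$ with a kernel of small width, depending on $B$, and normalize the determinant. On $V_1$ this gives an $\ell$-periodic $\tilde g$ with $g\le2\tilde g$, all of whose derivatives are bounded in terms of $B$. By (2.7) it suffices to obtain $|h^*\tilde g|\le4$ on $V_a$.

We make three corrections, and each time write $g$ for the structure obtained so far. Each Hamiltonian below is cut off outside a fixed thin tube, by a function independent of $y$. All bounds will depend only on $B$.

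*Step 1: orthogonality on the edges of $\Sigma$.* Near the edge $\phi=0$ take $H=\frac12k(y)\phi^2$. By (2.2) its time one map fixes the edge, and there it sends $X_1$ to $X_1+kX_2$ and fixes $X_2$. Choose $k=-g_{12}/g_{22}$, and treat the edge $\phi=\pi$ in the same way. After pulling back by this move $\Psi_1$, we have $g_{12}=0$ on both edges.

*Step 2: the length of $X_1$.* Put
$$
I(y,\phi)=\int_0^\phi\Big(\frac{g_{11}(y,0,\psi)}{\sin\psi}\Big)^{1/2}d\psi,\qquad I_0(\phi)=\int_0^\phi\frac{d\psi}{(\sin\psi)^{1/2}},\qquad \omega(y)=\frac{I(y,\pi)}{I_0(\pi)} .
$$
Define $Y$ and $\Phi$ by
$$
Y'=\omega(Y)^2,\quad Y(0)=0,\qquad I\big(Y(y),\Phi(y,\phi)\big)=\omega(Y(y))\,I_0(\phi). \tag{4.2}
$$
Then $Y(y+\ell')=Y(y)+\ell$ with $\ell'=\int_0^\ell\omega^{-2}$.

Near $\phi=0$, each of $I^2$ and $I_0^2$ is $\phi$ times a smooth positive function. The same holds at $\pi$ for the integrals taken from that end. So $(y,\phi)\mapsto(Y,\Phi)$ is a diffeomorphism of the closed strip $\Sigma$, and it lies in a bounded family.

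This diffeomorphism is $P_Y|_\Sigma$ followed by an $\ell$-periodic diffeomorphism of $\Sigma$ which preserves $y$ and fixes the edges. Join the latter to the identity by linear interpolation. The velocity has the form $w_t(y,\phi)\sin\phi\,\partial_\phi$ with $w_t$ smooth. Extend $w_t$ past the edges, with uniform bounds. By (2.2) the Hamiltonian $-uw_t$ produces exactly this velocity on $\Sigma$. Its time one map $\Psi_2$ is a move, and $h_2=\Psi_2P_Y$ restricts to $(Y,\Phi)$ on $\Sigma$.

Since $\eta|_\Sigma=\sin\phi\,dy$, we have $\lambda_{h_2}=Y'\sin\Phi/\sin\phi$ on $\Sigma$. Also $h_{2*}X_1=\Phi_\phi X_1$. Differentiating (4.2) in $\phi$ gives
$$
(h_2^*g)_{11}=(g_{11}\circ h_2)\,\Phi_\phi^2/\lambda_{h_2}=1\qquad\text{on }\Sigma .
$$
On the edges $h_2$ preserves the directions of both $X_1$ and $X_2=\pm\partial_y$. So after pulling back we still have $g_{12}=0$ there.

*Step 3: the angle.* By the derivative bounds, $|g_{12}|\le1$ in a uniform neighborhood of the edges. Choose $\chi(\phi)$ with values in $[0,1]$ and compact support in $(0,\pi)$, equal to $1$ outside that neighborhood. Take $H=\frac12ku^2$ with $k=\chi\,g_{12}(y,0,\phi)/\sin^2\phi$. Its time one map $\Psi_3$ fixes $\Sigma$, and there it fixes $X_1$ and sends $X_2$ to $X_2-k\sin^2\!\phi\,X_1$. After pulling back, on $\Sigma$ we have
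$$
g_{11}=1,\qquad |g_{12}|\le1,\qquad g_{22}=1+g_{12}^2\le2 .
$$
Thus $|g|\le3$ on $\Sigma$, and $|g|\le4$ in a uniform neighborhood of it.

The move $\Psi_3$ has period $\ell'$. We take its support so thin that $P_Y\Psi_3P_Y^{-1}$ is a move. Then $\Psi=\Psi_1\Psi_2P_Y\Psi_3P_Y^{-1}$ has the required properties. ∎

We combine the two propositions into the inductive step.

**Proposition 4.2.** *There is $B>1$ such that for every $g\in\mathcal G(B)$, of period $\ell$, there are a contact embedding $G:V\to V_1$ and a contact diffeomorphism $R$ of $W\setminus G(\Sigma)$ with the following properties.*

1. *$G\circ U_{\ell''}=U_\ell\circ G$ for some $\ell''\ge1$, and $G^*g\in\mathcal G(B)$.*
2. *$|dG|\le\frac12$.*
3. *$R$ commutes with $U_\ell$, $R=\rho$ outside $V_1$, and $R\circ G=G\circ\rho$ on $V\setminus\Sigma$.*
4. *As $g$ varies, the mappings $G$ form a bounded family. So do the restrictions of $R$ to $V\setminus G(V)$, and these move points by a uniformly bounded amount.*

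*Proof.* Leave $B$ undetermined for the moment, and take $h=\Psi P_Y$ from Proposition 4.1. The number $\ell'$ is bounded below in terms of $B$. So for large $\Lambda$ there is $b\in[1,2]$ such that $\ell'/b$ is an integer multiple of $2\pi/\Lambda$. Put
$$
G=h\,P_b\,E .
$$
The first assertion of (1) holds with $\ell''=\ell'/(b\beta)$, a positive integer multiple of $\ell_\Lambda$.

Choose $a'\geq 0$, depending only on $B$, with $P_b(V_{a'})\subset V_a$ for all $b\in[1,2]$. On $V_{a'}$ the structure $g'=(hP_b)^*g$ satisfies $|g'|\le C_1$ and $|dg'|\le C(B)$. By (4.1), the constant $C_1$ *does not depend on $B$*. For large $\Lambda$ we have $E(V)\subset V_{a'+1}$, and Proposition 3.2 and (2.7) give
$$
|G^*g|+|d(G^*g)|\le3C_0^2C_1+C(B)\,C_0^3\,\Lambda^{-1/2}. \tag{4.3}
$$
Fix $B=3C_0^2C_1+1$. Then fix $\Lambda$ so large that the preceding requirements hold, the last term of (4.3) is at most $1$, and $|dG|\le\frac12$. This proves (1) and (2). The mappings $G$ form a bounded family, since $E$ is now fixed and periodic.

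The functions $Z(y)=Y(b\beta y)$ form a bounded family, and $Z(y+\ell'')=Z(y)+\ell$. Take $R_Z$ from Lemma 2.3. If $s$ is large, independently of $g$, then $R_Z=P_Z\rho P_Z^{-1}$ on $c_sP_Z(V\setminus\Sigma)$. Hence
$$
R_Z\circ c_sP_Z=c_sP_Z\circ\rho\qquad\text{on }V\setminus\Sigma. \tag{4.4}
$$

For such an $s$, taken large enough, $E$ is isotopic to $c_sP_\beta$ inside $V_{a'+1}$. Indeed, first pass from $E$ to $c_tE$ with $t$ large, and then follow the image under $c_t$ of the isotopy in Proposition 3.2(1). Extending this isotopy, we get $E=\Psi_0c_sP_\beta$ on $V$. Here $\Psi_0$ is a fixed contact diffeomorphism which is supported in $V_{a'}$ and commutes with $U_{2\pi/\Lambda}$. Therefore
$$
G=\Psi'c_sP_Z,\qquad \Psi'=\Psi\,(P_YP_b)\,\Psi_0\,(P_YP_b)^{-1}.
$$
The mappings $\Psi'$ are moves and form a bounded family. They commute with $U_\ell$ by the choice of $b$.

Put $R=\Psi'R_Z\Psi'^{-1}$. Then (3) follows from (4.4). The sets $V\setminus c_sP_Z(V)$ lie in one fixed shell, so (4) follows from Lemma 2.3. ∎

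## 5. Bi-Lipschitz Lutz Twists

**Theorem 5.1.** *There is an admissible homeomorphism $f:W\to W$ which commutes with $U_1$ and equals $\rho$ outside $V$.*

*Proof.* Let $g_0$ be the identity matrix, with period $1$. Apply Proposition 4.2 repeatedly, to get $G_k$, $R_k$ and $g_k=G_k^*g_{k-1}\in\mathcal G(B)$ for $k\geq1$. At each step use the period $\ell''$ produced by the preceding one. Put
$$
F_0=\mathrm{id},\qquad F_k=G_1\circ\dots\circ G_k,\qquad \Omega_k=F_{k}\big(V\setminus G_{k+1}(V)\big),\qquad \mathcal C=\bigcap_kF_k(V).
$$
The set $\mathcal C$ is closed and lies in the interior of every $F_k(V)$. Define
$$
f=\rho\ \text{ outside }V,\qquad f=F_kR_{k+1}F_k^{-1}\ \text{ on }\Omega_k,\qquad f=\mathrm{id}\ \text{ on }\mathcal C. \tag{5.1}
$$
By Proposition 4.2(3), $f$ maps each $\Omega_k$ onto itself. Moreover the formula for $\Omega_{k-1}$ extends smoothly over $F_k(V\setminus V_1)$, where it agrees with the formula for $\Omega_k$, since both equal $F_k\rho F_k^{-1}$. So $f$ is a contact diffeomorphism of $W\setminus\mathcal C$. It commutes with $U_1$.

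For $x\in V\setminus G_{k+1}(V)$, the points $x$ and $R_{k+1}(x)$ can be joined in $V$ by a path of bounded length. Since $|dF_k|\le2^{-k}$, $f$ moves the points of $\Omega_k$ by $O(2^{-k})$. Hence $f$ and $f^{-1}$ are continuous at $\mathcal C$.

Next we estimate the derivative. From $F_k^*g_0=g_k$ we get $|A_{F_k}^{\pm1}|^2\le B$. Also
$$
\log|\lambda_{F_k}|=\sum_{j=1}^k\log|\lambda_{G_j}|\circ G_{j+1}\circ\dots\circ G_k .
$$
By Proposition 4.2(2) and (4), the gradient of the $j$-th term is $O(2^{j-k})$. Thus
$$
\big|\,d\log|\lambda_{F_k}|\,\big|\le C\qquad\text{on }V, \tag{5.2}
$$
independently of $k$. At the point $F_k(x)\in\Omega_k$, the norm of $f_*$ on the contact bundle is at most
$$
B\;|dR_{k+1}(x)|\;\Big|\frac{\lambda_{F_k}(R_{k+1}x)}{\lambda_{F_k}(x)}\Big|^{1/2}.
$$
By (5.2) this is bounded independently of $k$ and $x$. So on the tube $V_{-1}$, off $\mathcal C$, the norm is bounded by a constant $L\ge1$.

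Let $\alpha$ be a Legendrian curve in $V_{-1}$. If it misses $\mathcal C$, then $f$ multiplies its length by at most $L$. Otherwise split it at its first and last points in $\mathcal C$. Apply that bound to the two outer parts, and use the fact that $f$ fixes the ends of the middle part. In both cases the images of the end points of $\alpha$ are at Carnot–Carathéodory distance at most $L\operatorname{length}(\alpha)$. The same argument applies to $f^{-1}$. So $f$ is locally bi-Lipschitz.

Finally, the Jacobian of $F_k$ with respect to $\eta\wedge d\eta$ is $\lambda_{F_k}^2$. Divide a period of $V$ into pieces of $y$-length between $1$ and $2$. By (5.2), on each piece a fixed positive fraction of the integral of the Jacobian comes from $V\setminus V_1$. Since $F_{k+1}(V)\subset F_k(V_1)$, the volume of $F_k(V)/U_1$ decreases geometrically. Hence $\mathcal C$ has measure zero. ∎

Recall the Lutz twist along a positively transversal knot [6, §4.3]. Near the knot the structure is $\operatorname{Ker}(dt+\varrho^2d\psi)$, where $(\varrho,\psi)$ are polar coordinates on a disc. It is replaced by $\operatorname{Ker}(h_1(\varrho)\,dt+h_2(\varrho)\,d\psi)$. The vector $(h_1,h_2)$ turns counterclockwise from $(-1,-\varrho^2)$ near the center to $(1,\varrho^2)$ near the boundary, and $h_1$ has exactly one zero. The result is overtwisted. Up to isotopy it depends only on the transversal isotopy class of the knot.

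**Theorem 5.2.** *Let $O$ be a neighborhood of a transversal knot in a contact 3-manifold $(M,\xi)$, and let $\varepsilon>0$. There are a contact structure $\xi'$ and an admissible homeomorphism $(M,\xi)\to(M,\xi')$ which has compact support in $O$ and moves points by less than $\varepsilon$. The structure $\xi'$ is isotopic, with compact support in $O$, to the Lutz twist of $\xi$ along the knot.*

*Proof.* Let $\rho_0(\vartheta,r,z)=(\vartheta+\frac\pi2\chi(r),r,z)$, where $\chi=1$ for $r\le\frac12$ and $\chi=0$ for $r\ge1$. It extends by the identity to a diffeomorphism of $W$ commuting with all $U_t$. The mapping $\rho_0^{-1}f$ is the identity outside $V$. It is admissible from $\operatorname{Ker}\eta$ to the translation invariant structure $\xi'=\operatorname{Ker}(-\rho_0^*\eta)$. Outside $V$ the two structures agree, including their coorientations.

Embed $W$ in $\mathbb R^3$ by
$$
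(t,p,q)=(\phi-y,\ -e^u\cos\phi,\ e^u\sin\phi). \tag{5.3}
$$
Then $dp-q\,dt=e^u\eta$, and the $U_s$ become translations in $t$. Extend $\xi'$ by $\operatorname{Ker}(dp-q\,dt)$ and the mapping by the identity, and divide by $t\mapsto t+1$.

We identify $\xi'$ by Lutz's argument [10]. A $t$-invariant contact form is $\alpha+w\,dt$, with $\alpha$ and $w$ defined on the $(p,q)$-plane. The contact condition is $w\,d\alpha+\alpha\wedge dw\ne0$, so $w$ vanishes transversally. Suppose two such forms agree outside a compact set, and their zero sets $\{w=0\}$ are isotopic with compact support. After an isotopy and multiplication by a positive function, they have the same $w$. The contact condition is then convex in $\alpha$. By Gray's theorem the two structures are isotopic with compact support.

For $dp-q\,dt$ the zero set is the $p$-axis. The cross-section of $V$ is a disc around the upper unit semicircle. It meets the $p$-axis in two segments, one around $p=-1$ and one around $p=1$. For $\xi'$ these are replaced by their preimages under $\rho_0$, which join the same four end points in the other noncrossing way. Thus the two outer end points are joined, and so are the two inner ones. The new zero set consists of a line and one closed curve below it.

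The Lutz twist of $\operatorname{Ker}(dp-q\,dt)$ along $\{p=0,\ q=-1\}$ can be made $t$-invariant. Its zero set is the $p$-axis together with a small circle around $(0,-1)$. So $\xi'$ is isotopic to this twist.

Now conjugate the whole construction on $\mathbb R^3$ by the contact dilation $(t,p,q)\mapsto(t/k,p/k^2,q/k)$, with $k$ a large integer. It still descends to $t\in\mathbb R/\mathbb Z$. It is now supported in an arbitrarily thin neighborhood of the Legendrian knot $p=q=0$, and it moves points by $O(1/k)$. The twist is along the positive transversal push-off of that knot.

Every Legendrian knot has a neighborhood of this form. The given knot is transversally isotopic in $O$ to the positive push-off of a Legendrian knot in $O$; see [3]. The theorem follows. ∎

## 6. The Quasiconformal Classification

**Theorem 6.1.** *Let $M_0$ and $M_1$ be closed, connected, strongly pseudoconvex CR 3-manifolds, oriented by their contact structures. Every orientation preserving homeomorphism $M_1\to M_0$ is a uniform limit of admissible homeomorphisms. These are bi-Lipschitz and quasiconformal.*

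We use the following known results. In them $M$ is closed, connected and oriented, $O\subset M$ is open, plane fields are cooriented, and contact structures induce the given orientation.

* **(a)** (Lutz; [6, §4.3 and §4.5].) Finitely many Lutz twists bring a given contact structure into any prescribed homotopy class of plane fields. Two successive twists along the same knot form a full twist, and the result is homotopic to the original structure with support near the knot.
* **(b)** (Eliashberg [4]; [1, Theorem 1.1].) A plane field which is contact outside a compact subset of $O$ is homotopic, with compact support in $O$, to a contact structure.
* **(c)** (Eliashberg [4]; [1, Theorem 1.2] and Gray's theorem.) Let $O$ be connected. If two contact structures are overtwisted on $O$ and homotopic as plane fields with compact support in $O$, they are isotopic with compact support in $O$.

**Lemma 6.2.** *Let the contact structures $\xi$ and $\xi'$ be homotopic as plane fields with compact support in $O$. Then there is an admissible homeomorphism $(M,\xi)\to(M,\xi')$ which has compact support in $O$ and preserves each component of $O$.*

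*Proof.* The support of the homotopy meets only finitely many components, so we may assume that $O$ is connected. Apply Theorem 5.2 twice to each structure, so as to perform a full twist in $O$. By (a), the two resulting structures are overtwisted on $O$ and still homotopic with compact support in $O$. By (c) they are related by a diffeomorphism with compact support in $O$. Compose these mappings. ∎

*Proof of Theorem 6.1.* A homeomorphism of closed 3-manifolds is a uniform limit of diffeomorphisms, by Moise [12] and Munkres [14]. So it suffices to take two contact structures $\xi_1,\xi_0$ inducing the same orientation on one manifold $M$, and to approximate the identity by admissible mappings $(M,\xi_1)\to(M,\xi_0)$. Fix $\varepsilon>0$. By (a) and Theorem 5.2, after an admissible mapping which moves points by less than $\varepsilon$, we may assume that $\xi_1$ is homotopic to $\xi_0$.

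Cover $M$ by four open sets $O_0,\dots,O_3$ whose components have diameter less than $\varepsilon$. For example, take a fine triangulation, and let $O_i$ be the union of the open stars, in its barycentric subdivision, of the barycenters of the $i$-simplices. We remove these sets from the support of the homotopy one at a time.

Put $O'=\bigcup_{j>i}O_j$. Suppose a contact structure $\xi$ is joined to $\xi_0$ by a homotopy $\zeta_t$ with compact support $S\subset O_i\cup O'$. Choose $\chi\in C_c^\infty(O_i)$ with values in $[0,1]$, equal to $1$ near $S\setminus O'$. Consider the plane field
$$
\zeta(x)=\zeta_{\chi(x)}(x).
$$
It is homotopic to $\xi$ with compact support in $O_i$, and to $\xi_0$ with compact support in $O'$. It is contact outside the compact set
$$
S\cap\operatorname{supp}\chi\cap\operatorname{supp}(1-\chi)\subset O_i\cap O'.
$$
By (b) we can deform it in $O_i\cap O'$ to a contact structure $\xi'$. Lemma 6.2, applied to $O_i$, gives an admissible mapping $(M,\xi)\to(M,\xi')$ which moves points by less than $\varepsilon$. The structure $\xi'$ is homotopic to $\xi_0$ with compact support in $O'$.

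Start with $\xi=\xi_1$ and do this for $i=0,1,2,3$. At the last step $O'$ is empty, so we arrive at $\xi_0$. The composition of all the mappings is admissible and moves points by less than $5\varepsilon$. ∎

**Corollary 6.3.** *For two closed, connected, strongly pseudoconvex CR 3-manifolds, the following are equivalent.*

1. *They are bi-Lipschitz equivalent for their Carnot–Carathéodory distances.*
2. *They are quasiconformally equivalent, that is, Lempert's distance between them is finite.*
3. *They are homeomorphic as oriented manifolds.*

*Proof.* Theorem 6.1 shows that (3) implies (1) and (2). Conversely, a bi-Lipschitz or quasiconformal homeomorphism has at almost every point a Pansu differential which is a graded automorphism of the Heisenberg group [9, 11]. Its determinant is the square of its determinant on the contact plane, hence positive. So the homeomorphism preserves the orientation. ∎

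*Remark.* In particular, tightness is not a quasiconformal invariant, and neither is the homotopy class of the contact plane field. Every CR structure on an overtwisted 3-sphere is at finite distance from the unit sphere of $\mathbb C^2$, although no CR structure on that contact manifold is embeddable.

**Corollary 6.4.** *Every closed contact 3-manifold has a bi-Lipschitz quasiconformal self-homeomorphism which is not a uniform limit of contact diffeomorphisms. It can be chosen with compact support in any given open ball.*

*Proof.* Let $\varphi$ be a diffeomorphism which does not preserve $\xi$ and is isotopic to the identity with compact support in the ball. Then $\xi$ and $\varphi^*\xi$ are homotopic with compact support in the ball. Repeat the proof of Theorem 6.1 with each $O_i$ intersected with the ball. It shows that $\varphi$ is a uniform limit of admissible self-homeomorphisms of $(M,\xi)$ supported there.

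If all of these were uniform limits of contact diffeomorphisms, $\varphi$ would be one too. But a diffeomorphism which is such a limit preserves $\xi$, by the $C^0$-rigidity theorem of contact topology; see Müller and Spaeth [13]. ∎

*Remark.* The proof gives no bound on the dilatation of the approximations in Theorem 6.1. None can hold in general, since a homeomorphism which is a uniform limit of $K$-quasiconformal ones is quasiconformal. The least dilatation of a mapping from an overtwisted sphere to the standard one is not determined here, and the construction is specific to dimension three.
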